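\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Csp}{CSP}
\DeclareMathOperator{\Vcsp}{VCSP}
\DeclareMathOperator{\Opt}{Opt}
\DeclareMathOperator{\Feas}{Feas}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\LP}{LP}
\newcommand{\mA}{\mathbb A}
\newcommand{\mB}{\mathbb B}
\newcommand{\mC}{\mathbb C}
\newcommand{\mT}{\mathbb T}
\newcommand{\mQ}{\mathbb Q}

\title{A Dichotomy for Valued Reducts of Unary Structures,\\
and a General Reduction from Valued CSPs to CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

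\begin{abstract}
Bodirsky and Mottet proved that the constraint satisfaction problem (CSP) of every first-order reduct of a unary structure is in P or NP-complete. We extend this dichotomy to valued CSPs, where cost functions may take both finite and infinite values. The extension follows from a general theorem: every valued CSP that is definable over a finitely bounded homogeneous structure is polynomial-time Turing equivalent to the CSP of a first-order reduct of the same structure. Consequently, the Bodirsky--Pinsker conjecture is equivalent to its valued version, and every dichotomy for the reducts of such a structure extends to valued CSPs.
\end{abstract}

\section{Introduction}

A constraint satisfaction problem asks whether a set of constraints can be met. In a \emph{valued} constraint satisfaction problem (VCSP) the constraints also carry costs, and one asks for the cheapest way to meet them. Over finite domains both kinds of problems have been classified. Bulatov~\cite{Bulatov} and Zhuk~\cite{Zhuk} proved that every CSP is in P or NP-complete. Kolmogorov, Krokhin, and Rol\'inek~\cite{KKR}, following work of Thapper and \v{Z}ivn\'y~\cite{TZ} and of Kozik and Ochremiak~\cite{KO}, had already shown that this implies the same for VCSPs.

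Over infinite domains, Bodirsky and Pinsker conjectured a dichotomy for the CSPs of first-order reducts of finitely bounded homogeneous structures (see~\cite{BPP}). Bodirsky and Mottet~\cite{BM} proved it for reducts of unary structures, whose CSPs include all finite-domain CSPs. Bodor~\cite{Bodor} extended their theorem to $\omega$-categorical monadically stable structures. The corresponding conjecture for VCSPs is due to Bodirsky, Semani\v{s}inov\'a, and Lutz~\cite{BSL}, who gave a hardness condition and a tractability condition based on canonical fractional polymorphisms. Bodirsky, Bonnet, and Semani\v{s}inov\'a~\cite{BBS} confirmed it for cost functions definable over $(\mQ;<)$.

Here we prove the valued conjecture over unary structures. We also show that the valued conjecture as a whole follows from the classical one.

A \emph{valued structure} $\Gamma$ consists of a countable non-empty set $A$ and finitely many \emph{cost functions} $\phi\colon A^k\to\mQ\cup\{\infty\}$ of arities $k\geq 1$. The problem $\Vcsp(\Gamma)$ is the following.

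\medskip
\noindent\textbf{Input.} A finite sum $\Phi$ of cost functions of $\Gamma$ applied to variables, and $u\in\mQ$.\\
\textbf{Question.} Is there an assignment of elements of $A$ to the variables with $\Phi\leq u$?
\medskip

We call $\Gamma$ a \emph{valued reduct} of a structure $\mB$ with domain $A$ if each cost function takes finitely many values and the preimage of each value is first-order definable in $\mB$. If the only values are $0$ and $\infty$, we recover the CSPs of first-order reducts of $\mB$.

For an example over an infinite set without structure, take one cost function that charges $1$ if its two arguments differ, and another that charges $\infty$ if they are equal. The resulting VCSP is the multicut problem: delete as few edges of a multigraph as possible so that given pairs of vertices become disconnected. Every finite-domain VCSP is also the VCSP of a valued reduct of a unary structure.

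\begin{thm}\label{thm:unary}
If $\Gamma$ is a valued reduct of a unary structure $(A;U_1,\dots,U_n)$, then $\Vcsp(\Gamma)$ is in P or NP-complete.
\end{thm}

Only the classical part of this classification depends on the structure being unary. The optimisation part can be dealt with uniformly.

\begin{thm}\label{thm:equivalence}
Let $\mB$ be a first-order reduct of a finitely bounded homogeneous structure, and let $\Gamma$ be a valued reduct of $\mB$. Then $\mB$ has a finite-signature first-order reduct $\mA$ such that $\Vcsp(\Gamma)$ and $\Csp(\mA)$ are polynomial-time Turing equivalent.
\end{thm}

Both theorems come from a more precise result, which also locates the border to hardness. Let $\Opt(\Gamma)$ be the relational structure whose relations are the sets of optimal solutions of the functions expressible in $\Gamma$ (Section~\ref{sect:faces}). If $\Opt(\Gamma)$ pp-constructs the triangle $K_3$, then $\Vcsp(\Gamma)$ is NP-hard~\cite{BSL}.

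\begin{thm}\label{thm:reduction}
Let $\Gamma$ be a valued structure and let $c,e$ be positive integers such that $\Aut(\Gamma)$ has at most $2^{cn^e}$ orbits of $n$-tuples for every $n$. Suppose that $\Opt(\Gamma)$ does not pp-construct $K_3$. Then there is a structure $\mA$, formed by finitely many relations of $\Opt(\Gamma)$, such that $\Vcsp(\Gamma)$ can be solved in polynomial time with an oracle for $\Csp(\mA)$.
\end{thm}

The bound on the number of orbits holds for all valued reducts of homogeneous structures with a finite relational signature. Thus Theorem~\ref{thm:reduction} carries the reduction of~\cite{KKR} over to the whole scope of the Bodirsky--Pinsker conjecture. We do not prove that conjecture itself.

As in~\cite{KKR}, the algorithm first uses the oracle to remove the partial assignments that do not extend to feasible solutions, and then solves a linear program. The proof of correctness needs neither fractional polymorphisms, nor canonical functions, nor a Ramsey expansion. It is based on the smallest sets of feasible solutions that can be singled out by minimising a cost, which we call \emph{minimal faces} (Section~\ref{sect:faces}). We show that they have a Helly property (Section~\ref{sect:helly}). Together with a theorem of Herwig and Lascar~\cite{HL}, this allows us to replace minimal faces by compatible distributions on actual solutions (Section~\ref{sect:lifting}). We deduce that a linear program on minimal faces is exact (Section~\ref{sect:lp}). The consequences for unary and other structures are drawn in Section~\ref{sect:consequences}.

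\section{Notation}

We write $[n]$ for $\{1,\dots,n\}$. All structures are countable, and sets of variables are finite. Tuples are often viewed as maps $a\in A^X$ on a set $X$ of variables. For $Y\subseteq X$ we write $a|_Y$ for the restriction of $a$. Likewise $F|_Y$ is the projection of a set $F\subseteq A^X$, and $\mu|_Y$ is the marginal of a distribution $\mu$ on $A^X$.

For homogeneity, finite boundedness, and polymorphisms we follow~\cite{BM}. The group $\Aut(\Gamma)$ consists of the permutations of $A$ that preserve all cost functions. A permutation group is \emph{oligomorphic} if it has finitely many orbits of $n$-tuples for each $n$. A \emph{pp-formula} is an existentially quantified conjunction of atomic formulas. We call a relational structure a \emph{model-complete core} if its automorphism group is oligomorphic and all orbits of tuples are pp-definable.

\begin{thm}[\cite{Cores}]\label{thm:core}
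Every relational structure with an oligomorphic automorphism group has a homomorphism to an induced substructure that is a model-complete core.
\end{thm}

We use \emph{pp-constructions} in the sense of~\cite{BOP}. Homomorphically equivalent structures pp-construct the same structures. A pp-construction of $K_3$ uses finitely many relations, and the CSP of these relations is NP-hard. For an $m$-ary operation $g$ and $\pi\colon[m]\to[n]$, let $g^\pi(x_1,\dots,x_n)=g(x_{\pi(1)},\dots,x_{\pi(m)})$. The following combines two results of~\cite{BOP}: the characterisation of pp-constructions by uniformly continuous h1 clone homomorphisms, and the fact that a model-complete core pp-constructs its expansions by finitely many constants.

\begin{thm}[\cite{BOP}]\label{thm:bop}
Let $\mC$ be a model-complete core, let $S\subseteq C$ be finite, and let $\mathscr C$ be the set of polymorphisms $g$ of $\mC$ with $g(s,\dots,s)=s$ for all $s\in S$. Suppose that every $m$-ary $g\in\mathscr C$, for every $m$, is assigned an index $\xi(g)\in[m]$ that depends only on the restriction of $g$ to $S^m$, and that $\xi(g^\pi)=\pi(\xi(g))$ for all $\pi$. Then $\mC$ pp-constructs $K_3$.
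\end{thm}

\section{Valued Structures and Their Faces}\label{sect:faces}

Let $\Gamma$ be a valued structure with an oligomorphic automorphism group. \emph{Invariant} means invariant under $\Aut(\Gamma)$. For each $X$ there are finitely many invariant subsets of $A^X$, and an invariant function on $A^X$ takes finitely many values. In particular, all minima below are attained.

\subsection{Expressible Functions}

An \emph{expression} is a finite sum $\Psi=q_0+\sum_i q_i\phi_i(\bar x_i)$, where $q_0\in\mQ$, the other $q_i$ are non-negative rationals, and each $\phi_i$ is a cost function of $\Gamma$ or the equality constraint (with value $0$ if it holds and $\infty$ otherwise). We put $0\cdot\infty=\infty$, so a term with coefficient $0$ is a hard constraint. A function $\psi$ on $A^X$ is \emph{expressible} if
\[
\psi(a)=\min_{b\in A^Z}\Psi(a,b)
\]
for an expression $\Psi$ with additional variables $Z$. Expressible functions are invariant. They are closed under sums, non-negative rational multiples, adding constants, substituting variables, and minimising over variables.

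Let $\Feas(\psi)$ be the set on which $\psi$ is finite, and let $\Opt(\psi)$ be the set of minimisers of $\psi$ in $\Feas(\psi)$. Note that $\Feas(\psi)=\Opt(0\cdot\psi)$. The structure $\Opt(\Gamma)$ has domain $A$ and has the relation $\Opt(\psi)$ for every expressible $\psi$.

\begin{lem}\label{lem:opt}
\begin{enumerate}
\item If $P$ is a relation of $\Opt(\Gamma)$, and $\psi$ is expressible and finite somewhere on $P$, then the minimisers of $\psi$ on $P$ form a relation of $\Opt(\Gamma)$.
\item Every non-empty relation that is pp-definable in $\Opt(\Gamma)$ is a relation of $\Opt(\Gamma)$.
\item The CSP of any finitely many relations of $\Opt(\Gamma)$ reduces to $\Vcsp(\Gamma)$ in polynomial time.
\end{enumerate}
\end{lem}

\begin{proof}
If $P=\Opt(\theta)$, the set in (1) is $\Opt(q\theta+\psi)$ for all large $q$. For (2), replace each atom $\Opt(\theta)$ of the formula by $\theta$, add these functions, and minimise over the quantified variables. Item (3) is proved in~\cite[Section~4]{BSL}.
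\end{proof}

\subsection{Model-Complete Cores}

As over finite domains~\cite{KO}, we can pass to a core.

\begin{prop}\label{prop:core}
Let $\mC$ be a substructure of $\Opt(\Gamma)$ as in Theorem~\ref{thm:core}, and let $\Delta$ be the restriction of $\Gamma$ to $C$. Then every instance has the same minimum in $\Delta$ as in $\Gamma$. Moreover, $\Opt(\Delta)=\mC$ and $\Aut(\Delta)=\Aut(\mC)$, and this group has at most as many orbits of $n$-tuples as $\Aut(\Gamma)$.
\end{prop}

\begin{proof}
Let $h\colon\Opt(\Gamma)\to\mC$ be a homomorphism. It maps optimal assignments to optimal assignments, so every expressible function has the same minimum over $C$ as over $A$.

Let $O\subseteq C^n$ be an orbit of $\Aut(\mC)$. A pp-definition of $O$ in $\mC$ defines in $\Opt(\Gamma)$ a relation $\tilde O$ with $h(\tilde O)\subseteq O\subseteq\tilde O$. We claim that for all $a\in O$ and all expressible $\psi$ of arity $n+m$,
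\begin{equation}\label{eq:core}
\min\{\psi(a,b): b\in C^m\}=\min\{\psi(a',b): a'\in\tilde O,\ b\in A^m\}.
\end{equation}
We may assume that the right-hand side is finite. By Lemma~\ref{lem:opt}, the pairs that attain it form a relation $P$ of $\Opt(\Gamma)$. The set $P\cap C^{n+m}$ contains $h(P)\subseteq O\times C^m$ and is preserved by $\Aut(\mC)$. Hence it contains a pair $(a,b)$, which proves~\eqref{eq:core}.

By~\eqref{eq:core}, the minimum of $\psi(a,b)$ over $b\in C^m$ equals the minimum over $b\in A^m$. So the functions expressible in $\Delta$ are the restrictions of those expressible in $\Gamma$, and $\Opt(\Delta)=\mC$. The case $m=0$ shows that $\Aut(\mC)$ preserves $\Delta$, so the two groups coincide. Finally, the sets $\tilde O$ are non-empty and invariant, and they are pairwise disjoint because $h(\tilde O)\subseteq O$.
\end{proof}

\subsection{Faces}

\begin{defi}
A \emph{feasible set} is a non-empty set $Q\subseteq A^X$ of the form $\Feas(\psi)$ with $\psi$ expressible. A \emph{cost on $Q$} is an expressible function on $A^X$ that is finite on all of $Q$. A \emph{face} of $Q$ is the set of minimisers on $Q$ of a cost on $Q$. A \emph{minimal face} is a face that is minimal under inclusion.
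\end{defi}

The feasible sets are the non-empty relations that are pp-definable from the relations $\Feas(\phi)$, for $\phi$ in $\Gamma$. Every face is a relation of $\Opt(\Gamma)$, and $Q$ is a face of itself. If $Y\subseteq X$, we also regard a cost on $Q|_Y$ as a cost on $Q$.

\begin{exa}
Let $A$ be the disjoint union of two infinite sets $U_0,U_1$. Let $\Gamma$ consist of the hard constraint $x\neq y$ and the characteristic functions of $U_0$, $U_1$, and $U_1\times U_0$. The minimal faces of $A^2$ are the four sets $U_i\times U_j$. So a minimal face can consist of several orbits. At the extreme, if all cost functions take values in $\{0,\infty\}$, then every feasible set is its own only face.
\end{exa}

The following facts are used throughout, usually without reference.

\begin{lem}\label{lem:faces}
Let $Q\subseteq A^X$ be a feasible set and let $Y\subseteq X$.
\begin{enumerate}
\item A non-empty intersection of faces is a face. The minimisers of a cost on a face form a face.
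\item Every face contains a minimal face. Every cost is constant on each minimal face. A minimal face that meets a face is contained in it.
\item The projection of a face of $Q$ is a face of $Q|_Y$. The preimage in $Q$ of a face of $Q|_Y$ is a face of $Q$.
\item If $F$ is a face of $Q$, the minimal faces of $Q|_Y$ contained in $F|_Y$ are exactly the projections of the minimal faces contained in $F$.
\end{enumerate}
\end{lem}

\begin{proof}
There are finitely many faces. For (1), add the costs; for the second claim give the cost that defines the face a large weight. Item (2) follows from (1). For (3), let $Q=\Feas(\theta)$ and let $F$ be defined by the cost $\psi$. Minimising $\psi+0\cdot\theta$ over the variables outside $Y$ gives a cost that defines $F|_Y$. A preimage is defined by the same cost as the given face.

For (4), let $M$ be a minimal face and let $N\subseteq M|_Y$ be a face. The preimage of $N$ meets $M$ and hence contains it. So $N=M|_Y$, and $M|_Y$ is minimal. Conversely, let $N\subseteq F|_Y$ be minimal. Any minimal face in the intersection of $F$ with the preimage of $N$ projects onto $N$.
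\end{proof}

We write $\psi(M)$ for the value of a cost $\psi$ on a minimal face $M$.

\section{A Helly Property}\label{sect:helly}

From here to the end of Section~\ref{sect:exact} we assume that
\begin{center}
\emph{$\Aut(\Gamma)$ is oligomorphic, and $\Opt(\Gamma)$ is a model-complete core\\ that does not pp-construct $K_3$.}
\end{center}
The last two conditions enter only through Lemma~\ref{lem:gain}.

\subsection{Closed Walks}

Let $F$ be a face of a feasible set $Q\subseteq A^X$. Let $X_1,X_2,X_3\subseteq X$, let $\psi_i$ be a cost on $Q|_{X_i}$, and suppose that $\psi_1+\psi_2+\psi_3$ is constant on $F$.

A \emph{walk} is a sequence $a_0,\dots,a_n$ of elements of $F$ with labels $i_1,\dots,i_n\in[3]$ such that $a_{t-1}|_{X_{i_t}}=a_t|_{X_{i_t}}$ for all $t$. It is \emph{closed} if $a_n=a_0$. Its \emph{gain} is
\[
\sum_{t:\ i_t=2}\bigl(\psi_1(a_t)-\psi_1(a_{t-1})\bigr).
\]
The same definitions apply to sequences of minimal faces contained in $F$.

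\begin{lem}\label{lem:gain}
Every closed walk of minimal faces has gain $0$.
\end{lem}

The proof extracts a bounded set of significant arguments from each polymorphism. Such sets are a familiar source of hardness for promise CSPs~\cite{BBKO}.

\begin{proof}
We first treat closed walks of elements. Suppose that $a_0,\dots,a_n=a_0$ has non-zero gain. Let $S$ be the set of entries of the $a_t$, and let $\mathscr C$ be as in Theorem~\ref{thm:bop}, for the structure $\Opt(\Gamma)$.

Let $f\in\mathscr C$ be $k$-ary and let $I\subseteq[k]$. Apply $f$ to the tuple $a_t$ in the arguments from $I$ and to $a_0$ in the other arguments. Since $f$ preserves $F$, the results for $t=0,\dots,n$ form a closed walk with the labels $i_1,\dots,i_n$. Let $\gamma_f(I)$ be its gain. We have $\gamma_f([k])\neq0$. We claim that
\begin{equation}\label{eq:additive}
\gamma_f(I\cup J)=\gamma_f(I)+\gamma_f(J)\qquad\text{for disjoint } I,J.
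\end{equation}

Let $z(s,t)$ be the result of applying $f$ to $a_s$ in the arguments from $I$, to $a_t$ in those from $J$, and to $a_0$ in the others. In this grid, the step from $z(s-1,t)$ to $z(s,t)$ has label $i_s$, and the step from $z(s,t-1)$ to $z(s,t)$ has label $i_t$. Consider the walk around a unit square with labels $i_s$ and $i_t$. If $i_s=i_t$, all its steps have the same label, so its gain is $0$. Otherwise put
\[
\delta_i=\psi_i(z(s,t))-\psi_i(z(s-1,t))-\psi_i(z(s,t-1))+\psi_i(z(s-1,t-1)).
\]
Then $\delta_{i_s}=\delta_{i_t}=0$ and $\delta_1+\delta_2+\delta_3=0$, so all three numbers vanish. The gain around the square is $0$ or $\pm\delta_1$, hence $0$. The triangle with corners $z(t-1,t-1)$, $z(t,t-1)$, $z(t,t)$ also has gain $0$, since all its steps have label $i_t$. Summing over the squares and triangles below the diagonal, we find that the gain of $(z(t,t))_t$ is the gain of $(z(s,0))_s$ plus that of $(z(n,t))_t$. As $z(n,t)=z(0,t)$, this is~\eqref{eq:additive}.

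Call $\gamma_f(\{l\})$ the \emph{coefficient} of the $l$-th argument of $f$. Some coefficient is non-zero, and by~\eqref{eq:additive} the coefficients add up when arguments are identified. Each $\gamma_f(I)$ is a sum of at most $n$ differences of values of $\psi_1$. It therefore lies in a finite set $Z$ that does not depend on $f$. The partial sums of the positive coefficients are distinct elements of $Z$, and the same holds for the negative ones. So $f$ has at most $2|Z|$ non-zero coefficients.

Choose $f\in\mathscr C$ with the largest number of non-zero coefficients. We may assume that the first is non-zero. For an $m$-ary $g\in\mathscr C$, consider
\[
f(g(y_1,\dots,y_m),x_2,\dots,x_k).
\]
Identifying the $y_j$ gives an operation that agrees with $f$ on $S^k$. Hence $x_2,\dots,x_k$ have the same coefficients as in $f$, and the coefficients of the $y_j$ have a non-zero sum. By the choice of $f$, exactly one $y_j$ has a non-zero coefficient. Put $\xi(g)=j$. This index depends only on the restriction of $g$ to $S^m$, and $\xi(g^\pi)=\pi(\xi(g))$. By Theorem~\ref{thm:bop}, $\Opt(\Gamma)$ pp-constructs $K_3$, a contradiction. So closed walks of elements have gain $0$.

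The relations ``joined by a walk of length at most $n$'' form an increasing chain of invariant subsets of $F\times F$, which stabilises. Every walk of elements can thus be closed by a walk of bounded length. It follows that the gains of all walks of elements are bounded in absolute value.

Now let $M_0,\dots,M_n=M_0$ be a closed walk of minimal faces with gain $\gamma$. Every element of $M_{t-1}$ agrees on $X_{i_t}$ with some element of $M_t$. Following the walk $N$ times, we obtain a walk of elements with gain $N\gamma$. Since $N$ is arbitrary, $\gamma=0$.
\end{proof}

\subsection{Pins}

A \emph{pin} on a feasible set $Q\subseteq A^X$ is a pair $(Y,N)$, where $Y\subseteq X$ is non-empty and $N$ is a minimal face of $Q|_Y$. Its \emph{size} is $|Y|$. A tuple $a\in Q$ \emph{satisfies} the pin if $a|_Y\in N$. The next theorem resembles the Baker--Pixley theorem on near-unanimity operations~\cite{BakerPixley}.

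\begin{thm}[Helly property]\label{thm:helly}
There is an integer $r\geq2$, depending only on $\Gamma$, with the following property. Let $F$ be a face of a feasible set $Q$, and let finitely many pins on $Q$ be given. If every set of at most $r$ of the pins is satisfied by an element of $F$, then some element of $F$ satisfies all of them.
\end{thm}

We first allow the bound to depend on the size of the pins.

\begin{lem}\label{lem:helly}
For every $k$ there is an $r$ such that Theorem~\ref{thm:helly} holds for pins of size at most $k$.
\end{lem}

\begin{proof}
Up to renaming variables, there are finitely many pairs $(D,N)$ where $D$ is a feasible set in at most $k$ variables and $N$ is a minimal face of $D$. For each pair, fix a cost on $D$ whose values on $D$ are non-negative integers and which vanishes there exactly on $N$. Let $d\geq1$ be an integer bounding all these values.

Suppose that the pins $(Y_1,N_1),\dots,(Y_n,N_n)$ cannot be satisfied together in $F$, but any $n-1$ of them can. It suffices to bound $n$ in terms of $k$. Let $\theta_j$ be the cost fixed for $(Q|_{Y_j},N_j)$, and let $\theta=\sum_j\theta_j$. For non-empty $S\subseteq[n]$, the elements of $F$ that satisfy all pins outside $S$ form a face. Let $m(S)$ be the minimum of $\theta$ on this face, and let $F_S$ be the face on which it is attained. Then $1\leq m(S)\leq d$. Choose a minimal face $M_S\subseteq F_S$.

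Enumerate each $Y_j$ by a $k$-tuple, with repetitions if necessary. For $d$-element sets $S,T\subseteq[n]$, concatenate the enumerations of the $Y_j$ with $j\in T$ in increasing order of $j$. The projection of $M_S$ to this tuple of variables is an invariant relation $M_{S,T}\subseteq A^{dk}$. Colour each $2d$-element subset of $[n]$ by the list of all $m(S)$ and $M_{S,T}$, where $S$ and $T$ range over its $d$-element subsets, indexed by their positions in it. The number of colours is bounded in terms of $k$.

If $n$ is large, Ramsey's theorem gives a homogeneous set of size $3d+1$. Let its first $2d+1$ elements be
\[
u_1<\dots<u_d<p<v_1<\dots<v_d.
\]
Put $L=\{u_1,\dots,u_d\}$, $L'=\{v_1,\dots,v_d\}$, and $W=L\cup\{p\}\cup L'$. For $d$-element sets $S,T\subseteq W$, we can pad $S\cup T$ to size $2d$ using the last $d$ elements of the homogeneous set. Hence $m(S)$ has a constant value $m$, and $M_{S,T}$ depends only on the order type of the pair $(S,T)$.

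An element of $F_W$ violates at most $d$ pins, so $m(W)=m$. Therefore $M_S\subseteq F_W$ for all $d$-element sets $S\subseteq W$. We apply Lemma~\ref{lem:gain} to the face $F_W$, with
\[
X_1=\bigcup_{j\in L}Y_j,\quad X_2=Y_p,\quad X_3=\bigcup_{j\in L'}Y_j,\qquad
\psi_1=\sum_{j\in L}\theta_j,\quad\psi_2=\theta_p,\quad\psi_3=\sum_{j\in L'}\theta_j.
\]
The sum of the $\psi_i$ equals $m$ on $F_W$.

Start with $S=L$. For $i=d,\dots,1$, first replace $u_i$ by $p$, and then replace $p$ by $v_i$. The first replacement preserves the order type of $(S,L')$, so it is a step with label $3$ between the corresponding faces $M_S$. The second preserves the order type of $(S,L)$, so it is a step with label $1$. We arrive at $M_{L'}$. Both $M_{L'}$ and $M_L$ project onto $N_p$, so a step with label $2$ closes the walk. Its gain is $\psi_1(M_L)-\psi_1(M_{L'})=m\neq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:helly}]
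Let $k\geq2$ bound the arities in $\Gamma$, and take $r\geq2$ from Lemma~\ref{lem:helly}. Let $(Y_j,N_j)$ be pins of arbitrary size. For each $j$ there is an expression $\Psi_j$, in the variables $Y_j$ and new variables of its own, such that $Q_j=\Feas(\Psi_j)$ projects onto $Q|_{Y_j}$ and $\Opt(\Psi_j)$ projects onto $N_j$. Choose a minimal face $M_j$ of $Q_j$ contained in $\Opt(\Psi_j)$. Then $M_j|_{Y_j}=N_j$.

The conjunction $Q'$ of $Q$ and all $Q_j$ is a feasible set that projects onto $Q$ and onto each $Q_j$. Let $F'$ be the preimage of $F$ in $Q'$. For each $j$ and each term of $\Psi_j$, with set of variables $Y$, put the pin $(Y,M_j|_Y)$ on $Q'$.

Any $r$ of the new pins involve at most $r$ indices $j$. Take $a\in F$ that satisfies the old pins with these indices. Extend $a|_{Y_j}$ to an element of $M_j$ for these indices, and to an element of $Q_j$ for the others. This gives an element of $F'$ that satisfies the $r$ new pins. By Lemma~\ref{lem:helly}, some $b\in F'$ satisfies all new pins. Each term of $\Psi_j$ has the same value at $b$ as on $M_j$. So $b$ minimises every $\Psi_j$, and hence satisfies all old pins.
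\end{proof}

From now on $r$ is the number from Theorem~\ref{thm:helly}.

\subsection{Minimal Faces Are Determined Locally}

The next proposition is the only place where we need the bound on the number of orbits.

\begin{prop}\label{prop:local}
Suppose that $\Aut(\Gamma)$ has at most $2^{cn^e}$ orbits of $n$-tuples for every $n$. If two minimal faces of a feasible set have the same projection to every set of at most $e\binom r2$ variables, then they are equal.
\end{prop}

\begin{proof}
Suppose not. After projecting to a smallest set of variables on which the two faces differ, we have distinct minimal faces $M,M'$ of a feasible set $Q\subseteq A^X$ that agree on all proper subsets of $X$, where $|X|>e\binom r2$.

Let $q\geq|X|$ be a prime, and view $X$ as a subset of the field $\mathbb F_q$. For $b\in A^{X\times\mathbb F_q}$ and a polynomial $f$ over $\mathbb F_q$ of degree at most $e$, define $b_f\in A^X$ by $b_f(x)=b(x,f(x))$. Let $Q'$ be the set of all $b$ such that $b_f\in Q$ for all these $f$. For each $a\in Q$, the set $Q'$ contains the map $(x,u)\mapsto a(x)$. So $Q'$ is a feasible set, and each projection $b\mapsto b_f$ maps it onto $Q$.

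For each $f$ choose $N_f\in\{M,M'\}$ arbitrarily, and consider the pins $b_f\in N_f$. Two distinct polynomials agree in at most $e$ points. Hence any $r$ of them take pairwise distinct values at some $x_0\in X$. Choose $a\in M$ and $a'\in M'$ that agree outside $x_0$. Put $b(x,u)=a(x)$ for $x\neq x_0$, and choose each $b(x_0,u)$ from $\{a(x_0),a'(x_0)\}$. Every $b_f$ is then $a$ or $a'$, so $b\in Q'$, and the choices can be made so that the $r$ given pins are satisfied.

By Theorem~\ref{thm:helly}, all pins can be satisfied. Since $M$ and $M'$ are disjoint and invariant, the $2^{q^{e+1}}$ choices of $(N_f)_f$ give tuples of length $q|X|$ in pairwise distinct orbits. This is impossible for large $q$.
\end{proof}

\section{Lifting Minimal Faces}\label{sect:lifting}

Our linear program will assign probabilities to minimal faces. The following theorem converts them into probabilities of actual tuples.

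\begin{thm}[Lifting theorem]\label{thm:lifting}
Let $R\subseteq A^V$ be a feasible set. For each minimal face $M$ of $R$ there is a finitely supported probability distribution $\mu_M$ on $M$, with rational values, such that for all minimal faces $M,M'$ and all $Y\subseteq V$,
\[
M|_Y=M'|_Y\quad\Longrightarrow\quad\mu_M|_Y=\mu_{M'}|_Y.
\]
\end{thm}

Compatible tuples are easy to choose along an infinite tree. We replace this tree by a finite graph that can be folded onto a small tree while any $r$ given vertices are kept under control. The Helly property then takes care of all vertices at once.

We may assume that $R$ has at least two minimal faces. Let $E$ be the finite set of triples $e=(M_e,M'_e,Y_e)$, where $M_e\neq M'_e$ are minimal faces, $Y_e\subseteq V$, and $M_e|_{Y_e}=M'_e|_{Y_e}$. A \emph{labelled graph} is a multigraph in which every vertex $u$ carries a minimal face $M_u$ and every edge carries a label $e\in E$; an $e$-edge must join a vertex with face $M_e$ to one with face $M'_e$. A \emph{solution} is a map $s$ from the vertices to $R$ whose values at the ends of each $e$-edge agree on $Y_e$. It is \emph{correct at $u$} if $s(u)\in M_u$. The notion of a solution refers only to the edge labels, and we also use it for graphs without faces at their vertices.

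The minimal faces themselves form a labelled graph with edge set $E$. It is connected, since $Y_e$ may be empty. Let $T$ be its universal covering tree. By choosing values outwards from a root, we obtain a solution $s$ of $T$ that is correct everywhere.

For vertices $x,y$ of $T$, write $x\sim_e y$ if the path between them contains no $e$-edge. For a non-empty word $w=e_1\cdots e_l$, let $\sim_w$ be the composition of the relations $\sim_{e_1},\dots,\sim_{e_l}$. A \emph{subword} need not be contiguous.

\begin{lem}\label{lem:subword}
If $w$ is a non-empty subword of the sequence of labels on the path from $x$ to $y$ in $T$, then $x\not\sim_w y$.
\end{lem}

\begin{proof}
Let $g_1,\dots,g_l$ be edges of the path, in order, with the labels $w=e_1\cdots e_l$. If $x=u_0\sim_{e_1}u_1\sim_{e_2}\dots\sim_{e_l}u_l$, then by induction $u_i$ lies on the same side of $g_i$ as $x$. So $u_l\neq y$.
\end{proof}

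\subsection{A Finite Substitute for the Tree}

A structure is \emph{$\mathcal F$-free} if no member of $\mathcal F$ has a homomorphism to it.

\begin{thm}[Herwig and Lascar, {\cite[Theorem~3.2]{HL}}]\label{thm:hl}
Let $\mathcal F$ be a finite set of finite structures with a finite relational signature. Let $\mT_0$ be a finite substructure of an $\mathcal F$-free structure $\mT$, and let $P$ be a set of partial automorphisms of $\mT_0$ that extend to automorphisms of $\mT$. Then $\mT_0$ is a substructure of a finite $\mathcal F$-free structure in which all members of $P$ extend to automorphisms.
\end{thm}

\begin{lem}\label{lem:graph}
For every $\ell$ there is a finite labelled graph $H$, with equivalence relations $\sim_e$ $(e\in E)$ on its vertices, such that the following hold.
\begin{enumerate}
\item[(H1)] For every $e\in E$ there are $e$-edges. The two ends of a uniformly random $e$-edge are uniformly distributed on the vertices with face $M_e$ and on those with face $M'_e$, respectively.
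\item[(H2)] The ends of an $e$-edge are $\sim_f$-equivalent for all $f\neq e$.
\item[(H3)] For all vertices $z_1,\dots,z_r$ of $H$ there are vertices $x_1,\dots,x_r$ of $T$ with $M_{x_i}=M_{z_i}$ such that $z_i\sim_w z_j$ implies $x_i\sim_w x_j$, for all $i,j$ and all non-empty words $w$ of length at most $\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
For a vertex $x$ of $T$, let $\beta(x)$ be the tuple of its $\sim_e$-classes, indexed by $e\in E$. The map $\beta$ is injective. Let $\mT$ be the structure whose domain is the disjoint union of the quotients $T/{\sim_e}$, and which has for each minimal face $M$ the relation $S_M=\{\beta(x):M_x=M\}$. The deck transformations of $T$ induce automorphisms of $\mT$ that act transitively on each $S_M$.

For each $e$ choose an $e$-edge $x_ey_e$ of $T$. Let $\mT_0$ be the substructure on the entries of the tuples $\beta(x_e)$ and $\beta(y_e)$. Let $m\geq|E|$ be large in terms of $r$, $\ell$, and $|E|$. Let $\mathcal F$ consist, up to isomorphism, of the structures with at most $m$ elements that have no homomorphism to $\mT$. We apply Theorem~\ref{thm:hl} to all partial automorphisms of $\mT_0$ that extend to $\mT$, and obtain a finite structure $\mT_1$. Every substructure of $\mT_1$ with at most $m$ elements has a homomorphism to $\mT$.

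The chosen tuples that belong to $S_M$ lie in a single orbit $\Omega_M$ of $\Aut(\mT_1)$. These orbits are pairwise disjoint, because the relations $S_M$ are pairwise disjoint in $\mT$. The vertices of $H$ with face $M$ are the elements of $\Omega_M$. The $e$-edges are the pairs in the orbit of $(\beta(x_e),\beta(y_e))$. Two vertices are $\sim_e$-equivalent if they have the same $e$-th entry. Then (H1) holds by transitivity, and (H2) holds because it holds for the chosen edges.

For (H3), choose a sequence of vertices witnessing each valid statement $z_i\sim_w z_j$ with $|w|\leq\ell$. These vertices and the $z_i$ have at most $m$ entries in total, by the choice of $m$. A homomorphism from the substructure on these entries to $\mT$ sends each such vertex $u$ to a tuple $\beta(x)$ with $M_x=M_u$. It preserves equality of entries, and therefore all the witnessing sequences.
\end{proof}

\subsection{Folding the Graph onto a Tree}

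Let $o$ be the number of orbits of $\Aut(\Gamma)$ on $R\times R$, and let $H$ be given by Lemma~\ref{lem:graph} for $\ell=2ro$.

\begin{lem}\label{lem:fold}
For all vertices $z_1,\dots,z_r$ of $H$, there is a solution of $H$ that is correct at $z_1,\dots,z_r$.
\end{lem}

\begin{proof}
Take $x_1,\dots,x_r$ from (H3). Cut the subtree of $T$ spanned by these vertices at the $x_i$ and at its branching vertices. This gives at most $2r$ paths. We first shorten them.

Let $\rho_e$ be the relation ``agree on $Y_e$'' on $R$. If one of the paths leads from $x$ to $y$ and has labels $e_1,\dots,e_n$, then $(s(x),s(y))\in\rho_{e_1}\circ\dots\circ\rho_{e_n}$. The relations $\rho_{e_1}\circ\dots\circ\rho_{e_t}$ are invariant and increase with $t$. Keep $e_1$ and those $e_t$ at which the relation grows. This leaves a subword of length at most $o$ with the same composition. Replace the path by a path from $x$ to $y$ labelled by this subword.

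We obtain an edge-labelled tree $T'$ with at most $\ell$ edges that contains $x_1,\dots,x_r$. It has a solution $s'$ with $s'(x_i)=s(x_i)$ for all $i$. If $x_i\neq x_j$ and $w$ is the word on the path from $x_i$ to $x_j$ in $T'$, then $w$ is a subword of the corresponding word in $T$. By Lemma~\ref{lem:subword} and (H3),
\begin{equation}\label{eq:far}
z_i\not\sim_w z_j.
\end{equation}

Let $g$ be an edge of $T'$ together with a direction, and let $\bar g$ be its reverse. Say that $x_i$ is \emph{behind} $g$ if there is a path in $T'$ that starts at $x_i$ and ends with $g$; let $w(i,g)$ be the word on this path. Define a set of vertices of $H$ by
\[
C(g)=\{u: z_i\sim_{w(i,g)}u\text{ for some $i$ such that $x_i$ is behind } g\}.
\]
These sets have three properties.
\begin{enumerate}
\item[(a)] If $x_i$ is behind $g$, then $z_i\in C(g)$. If $g'$ precedes $g$ on a path, then $C(g')\subseteq C(g)$. Both statements hold because the relations $\sim_e$ are reflexive.
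\item[(b)] If $g$ has label $f$, then $C(g)$ is a union of $\sim_f$-classes. By (H2), only $f$-edges of $H$ leave $C(g)$.
\item[(c)] $C(g)\cap C(\bar g)=\emptyset$. Indeed, suppose that $z_i\sim_{w(i,g)}u$ and $z_j\sim_{w(j,\bar g)}u$. Both words end with the label $f$ of $g$. Since $\sim_f$ is transitive, we get $z_i\sim_w z_j$ for the word $w$ on the path from $x_i$ to $x_j$. This contradicts~\eqref{eq:far}.
\end{enumerate}

Root $T'$ at $x_1$ and direct all edges towards the root. For a vertex $u$ of $H$, let $P(u)$ be the set of these edges $g$ with $u\in C(g)$. By (a), $P(u)$ contains with each edge all edges between it and the root. If neither of two edges $g,g'$ lies between the other and the root, then $g'$ precedes $\bar g$ on a path. By (a) and (c), they cannot both belong to $P(u)$. So $P(u)$ is the edge set of the path from some vertex $p(u)$ to the root.

The vertex $x_i$ is behind $g$ if $g$ lies on its path to the root, and behind $\bar g$ otherwise. By (a) and (c), $p(z_i)=x_i$. If $u$ and $u'$ are joined by an $e$-edge, then by (b) all edges in the symmetric difference of $P(u)$ and $P(u')$ have label $e$. These edges form the path from $p(u)$ to $p(u')$, so $s'(p(u))$ and $s'(p(u'))$ agree on $Y_e$. Hence $s'\circ p$ is the required solution.
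\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lifting}]
The solutions of $H$ form a feasible set, with one copy of $V$ for each vertex. Its projection to each copy is $R$, because every constant map to $R$ is a solution. So correctness at a vertex is a pin. By Lemma~\ref{lem:fold} and Theorem~\ref{thm:helly}, $H$ has a solution $t$ that is correct everywhere.

Let $\mu_M$ be the distribution of $t(u)$ for a uniformly random vertex $u$ with face $M$. The values of $t$ at the ends of a random $e$-edge agree on $Y_e$. By (H1), they have the distributions $\mu_{M_e}$ and $\mu_{M'_e}$. So these distributions have the same marginal on $Y_e$.
\end{proof}

\section{Reducing Valued CSPs to CSPs}\label{sect:lp}

\subsection{An Exact Linear Program}\label{sect:exact}

Assume in addition the bound on the number of orbits from Theorem~\ref{thm:reduction}. Let $k$ be at least the bound from Proposition~\ref{prop:local} and at least the arities in $\Gamma$. Put $K=(r+1)k$.

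Let $\Phi$ be an instance with variables $V$ such that $R=\Feas(\Phi)$ is non-empty. In this section, $U$ ranges over the non-empty subsets of $V$ of size at most $K$. Let $\Phi_U$ be the sum of the terms of $\Phi$ whose set of variables is exactly $U$. It is a cost on $R|_U$.

The linear program has for each $U$ a probability distribution $\lambda_U$ on the minimal faces of $R|_U$. It minimises
\[
\sum_U\sum_N\lambda_U(N)\,\Phi_U(N)
\]
subject to
\begin{equation}\label{eq:marginal}
\lambda_Y(N')=\sum_{N:\ N|_Y=N'}\lambda_U(N)
\end{equation}
for all $\emptyset\neq Y\subseteq U$ and all minimal faces $N'$ of $R|_Y$. Let $\LP(\Phi)$ be its optimal value. Each minimal face $M$ of $R$ gives a solution $\delta^M$ of value $\Phi(M)$, in which $\delta^M_U$ is concentrated on $M|_U$. Hence $\LP(\Phi)\leq\min\Phi$.

\begin{thm}\label{thm:exact}
$\LP(\Phi)=\min\Phi$.
\end{thm}

We follow a plan used by Thapper and \v{Z}ivn\'y for finite domains~\cite{TZSA}: find an actual solution inside the support of an optimal solution of the relaxation. Let $B_U$ be the set of minimal faces of $R|_U$ that have positive probability in some optimal solution. By averaging the optimal vertices of the linear program, we obtain a rational optimal solution $\lambda$ in which each $\lambda_U$ has support $B_U$. By~\eqref{eq:marginal},
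\begin{equation}\label{eq:consistent}
B_Y=\{N|_Y:N\in B_U\}\qquad\text{for }\emptyset\neq Y\subseteq U.
\end{equation}

The first step uses a symmetric instance, similar to the multiset constructions in~\cite{KTZ}.

\begin{lem}\label{lem:support}
For each $U$ there is a face $F_U$ of $R|_U$ such that $B_U$ is the set of minimal faces contained in $F_U$.
\end{lem}

\begin{proof}
Take the distributions $\mu_M$ from Theorem~\ref{thm:lifting}. For a minimal face $N$ of $R|_U$, put $\mu_N=\mu_M|_U$, where $M$ is any minimal face of $R$ with $M|_U=N$. This does not depend on the choice of $M$. Let $\nu_U=\sum_N\lambda_U(N)\mu_N$. By~\eqref{eq:marginal}, $\nu_U|_Y=\nu_Y$ for $\emptyset\neq Y\subseteq U$.

Let $n$ be a common denominator of all values of the $\nu_U$. Let $W_U$ be the finite set of sequences $w\in(R|_U)^n$ in which each tuple $a$ occurs exactly $n\,\nu_U(a)$ times. The group $\Sym(n)$ acts transitively on $W_U$. This action commutes with the entrywise restriction $w\mapsto w|_Y$, which therefore maps the uniform distribution on $W_U$ to the uniform distribution on $W_Y$.

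Take the disjoint union $X$ of the sets $W_{\{v\}}$ as a set of variables. For $b\in A^X$ and $w\in W_U$, define $b[w]\in A^U$ by $b[w](v)=b(w|_{\{v\}})$. Put
\[
Q=\{b\in A^X: b[w]\in R|_U\text{ for all $U$ and all $w\in W_U$}\},\qquad
\Psi(b)=\sum_U\frac1{|W_U|}\sum_{w\in W_U}\Phi_U(b[w]).
\]
For each $a\in R$, the set $Q$ contains the map that has the constant value $a(v)$ on each $W_{\{v\}}$. So $Q$ is a feasible set, each projection $b\mapsto b[w]$ maps $Q$ onto $R|_U$, and $\Psi$ is a cost on $Q$.

Let $P$ be a minimal face of $Q$. Its projection $P[w]$ is a minimal face of $R|_U$. Let $\lambda^P_U$ be the distribution of $P[w]$ for a uniformly random $w\in W_U$. Then $\lambda^P$ satisfies~\eqref{eq:marginal} and has value $\Psi(P)$. Since the minimum of $\Psi$ on $Q$ is attained on a minimal face, it is at least $\LP(\Phi)$.

For $l\in[n]$, let $b_l\in A^X$ send each sequence to its $l$-th entry. Then $b_l[w]=w_l$, so $b_l\in Q$. For a uniformly random $w\in W_U$, the entry $w_l$ has distribution $\nu_U$. Hence $\Psi(b_l)=\LP(\Phi)$, and all $b_l$ lie in the face $F$ of minimisers of $\Psi$.

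Fix $w\in W_U$ and put $F_U=F[w]$. This face contains all entries of $w$. So it meets, and therefore contains, every member of $B_U$. Conversely, a minimal face in $F_U$ has the form $P[w]$ for a minimal face $P\subseteq F$. It has positive probability in the optimal solution $\lambda^P$, so it belongs to $B_U$.
\end{proof}

The second step adapts the argument that local consistency implies global consistency in the presence of a near-unanimity operation~\cite{JCC}.

\begin{lem}\label{lem:global}
There is a minimal face $M$ of $R$ such that $M|_U\in B_U$ for all $U$.
\end{lem}

\begin{proof}
A \emph{cell} is a non-empty subset of $V$ of size at most $k$. We choose a minimal face $N_C$ of $R|_C$ for one cell $C$ after another, and maintain the following condition.
\begin{quote}
$(*)$\quad For every non-empty set $\mathcal S$ of at most $r$ cells treated so far, there is $P\in B_{\bigcup\mathcal S}$ with $P|_C=N_C$ for all $C\in\mathcal S$.
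\end{quote}

Let $D$ be the next cell. Let $\mathcal S$ range over the sets of at most $r$ treated cells, including the empty set, and put $U(\mathcal S)=D\cup\bigcup\mathcal S$. Note that $|U(\mathcal S)|\leq K$. Let $Q$ be the set of families $(a_{\mathcal S})_{\mathcal S}$ of tuples $a_{\mathcal S}\in R|_{U(\mathcal S)}$ that all agree on $D$. It is a feasible set, and it projects onto each $R|_{U(\mathcal S)}$. Let $F$ be the set of families in $Q$ with $a_{\mathcal S}\in F_{U(\mathcal S)}$ for all $\mathcal S$. Consider the pins
\[
a_{\mathcal S}|_C\in N_C\qquad(C\in\mathcal S).
\]

Any $r$ of these pins involve a set $\mathcal T$ of at most $r$ cells. By $(*)$ and~\eqref{eq:consistent}, there is $P\in B_{U(\mathcal T)}$ with $P|_C=N_C$ for all $C\in\mathcal T$. Pick $a\in P$. For each $\mathcal S$, the restriction of $a$ to $U(\mathcal S\cap\mathcal T)$ lies in a member of $B_{U(\mathcal S\cap\mathcal T)}$. By~\eqref{eq:consistent}, this restriction extends to some $a_{\mathcal S}\in F_{U(\mathcal S)}$. The resulting family belongs to $F$ and satisfies the given pins. In particular $F$ is non-empty, and so it is a face.

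By Theorem~\ref{thm:helly}, some element of $F$ satisfies all pins. These elements form a face; choose a minimal face in it. Its projection to the component $\mathcal S$ belongs to $B_{U(\mathcal S)}$ by Lemma~\ref{lem:support}. All these projections have the same projection to $D$, which we take as $N_D$. This preserves $(*)$.

When all cells have been treated, $(*)$ shows that any $r$ of the pins $(C,N_C)$ can be satisfied in $R$. By Theorem~\ref{thm:helly}, there is a minimal face $M$ of $R$ with $M|_C=N_C$ for all cells $C$.

Finally, fix $U$. By $(*)$ and~\eqref{eq:consistent}, any $r$ of the pins $(C,N_C)$ with $C\subseteq U$ can be satisfied in $F_U$. By Theorem~\ref{thm:helly} again, there is $P\in B_U$ with $P|_C=N_C$ for all cells $C\subseteq U$. Proposition~\ref{prop:local} gives $M|_U=P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Take $M$ from Lemma~\ref{lem:global}. For small $\varepsilon>0$, the vector $(\lambda-\varepsilon\delta^M)/(1-\varepsilon)$ is non-negative, and hence a solution of the linear program. Its value $(\LP(\Phi)-\varepsilon\Phi(M))/(1-\varepsilon)$ is at least $\LP(\Phi)$. So $\Phi(M)\leq\LP(\Phi)$.
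\end{proof}

\subsection{The Algorithm}

We now drop the assumption that $\Opt(\Gamma)$ is a model-complete core.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Let $\mC$ and $\Delta$ be as in Proposition~\ref{prop:core}. Then $\Vcsp(\Gamma)$ and $\Vcsp(\Delta)$ are the same problem. Since $\Opt(\Delta)=\mC$ is homomorphically equivalent to $\Opt(\Gamma)$, it does not pp-construct $K_3$. So Theorem~\ref{thm:exact} applies to $\Delta$, with some constant $K$.

Let $\mA'$ be the structure on $C$ whose relations are the sets $\Feas(\phi)$ for the cost functions $\phi$ of $\Delta$, and the orbits of tuples of length at most $K$. By Lemma~\ref{lem:opt}, these are relations of $\mC$. Let $\mA$ consist of the corresponding relations of $\Opt(\Gamma)$. Then $\mA$ and $\mA'$ are homomorphically equivalent, so they have the same CSP.

Given an instance $\Phi$, one oracle call decides whether $R=\Feas(\Phi)$, taken in $\Delta$, is empty. If it is, reject. Otherwise, for every $U$ and every orbit $O\subseteq C^U$, one call decides whether $O\subseteq R|_U$. Thus polynomially many calls determine all sets $R|_U$.

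Up to renaming variables, there are finitely many feasible sets in at most $K$ variables. Their minimal faces, the projections of these faces, and the values of the cost functions on them can be stored in a fixed table. So we can write down and solve the linear program in polynomial time. By Theorem~\ref{thm:exact}, its value is the minimum of $\Phi$.
\end{proof}

\section{Valued Reducts of Unary Structures and Other Consequences}\label{sect:consequences}

A homogeneous structure with finitely many relations of arity at most $e$, where $e\geq2$, has $2^{O(n^e)}$ orbits of $n$-tuples. Its automorphisms preserve its valued reducts, so these satisfy the bound in Theorem~\ref{thm:reduction}. If the structure is also finitely bounded, the VCSPs of its valued reducts are in NP~\cite[Section~3]{BSL}.

\begin{proof}[Proof of Theorem~\ref{thm:equivalence}]
The relations of $\Opt(\Gamma)$ are preserved by $\Aut(\mB)$. Since $\mB$ is $\omega$-categorical, they are first-order definable in $\mB$. If $\Opt(\Gamma)$ pp-constructs $K_3$, let $\mA$ consist of the relations used in the construction. By Lemma~\ref{lem:opt}(3), both $\Csp(\mA)$ and $\Vcsp(\Gamma)$ are then NP-complete. Otherwise take $\mA$ from Theorem~\ref{thm:reduction}; the converse reduction is again Lemma~\ref{lem:opt}(3).
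\end{proof}

The next theorem implies Theorem~\ref{thm:unary}.

\begin{thm}\label{thm:unary-precise}
Let $\Gamma$ be a valued reduct of a unary structure $(A;U_1,\dots,U_n)$. If $\Opt(\Gamma)$ pp-constructs $K_3$, then $\Vcsp(\Gamma)$ is NP-complete. Otherwise it is in P.
\end{thm}

\begin{proof}
The structure $(A;U_1,\dots,U_n)$ is homogeneous and finitely bounded. This gives the first statement, as in the previous proof. In the second case, take $\mA$ from Theorem~\ref{thm:reduction}. It is a finite-signature reduct of a unary structure that does not pp-construct $K_3$. By the theorem of Barto and Pinsker~\cite{BartoPinsker}, the model-complete core of such a structure has a Siggers polymorphism modulo endomorphisms. Bodirsky and Mottet~\cite{BM} proved that this condition puts $\Csp(\mA)$ in P. Hence $\Vcsp(\Gamma)$ is in P.
\end{proof}

By Theorem~\ref{thm:equivalence}, every classification of all reducts of a structure in the scope of the Bodirsky--Pinsker conjecture extends in the same way. The references in the next statement are to the classical dichotomies.

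\begin{cor}
The VCSP of every valued reduct of each of the following structures is in P or NP-complete:
\begin{itemize}
\item every $\omega$-categorical monadically stable structure~\cite{Bodor};
\item the countably infinite Johnson graphs~\cite{BB};
\item every countably infinite homogeneous graph~\cite{BPgraphs,BMPP};
\item the random tournament~\cite{MP} and the random partial order~\cite{KP};
\item the homogeneous binary branching C-relation~\cite{BJP}.
\end{itemize}
\end{cor}

For $(\mQ;<)$, the same argument derives the complexity dichotomy of~\cite{BBS} from that of~\cite{BK}.

In an equivalent formulation~\cite{BKOPP}, the Bodirsky--Pinsker conjecture states that a finite-signature reduct of a finitely bounded homogeneous structure has a CSP in P unless it pp-constructs $K_3$. The conjecture of~\cite{BSL} makes the same statement for valued reducts and valued pp-constructions.

\begin{cor}\label{cor:conjectures}
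The Bodirsky--Pinsker conjecture is equivalent to the conjecture of Bodirsky, Semani\v{s}inov\'a, and Lutz.
\end{cor}

\begin{proof}
The two notions of pp-construction agree on relational structures with oligomorphic automorphism groups~\cite{BBS}, so the valued conjecture contains the classical one. Conversely, suppose that $\Gamma$ does not pp-construct $K_3$ in the sense of~\cite{BSL}. Such constructions may use all relations of $\Opt(\Gamma)$. So neither $\Opt(\Gamma)$ nor the structure $\mA$ from Theorem~\ref{thm:reduction} pp-constructs $K_3$. The classical conjecture then puts $\Csp(\mA)$, and with it $\Vcsp(\Gamma)$, in P.
\end{proof}

\section{Future Work}

An unconditional dichotomy for all valued reducts of finitely bounded homogeneous structures remains open. By Corollary~\ref{cor:conjectures}, the only missing ingredient is the classical conjecture.

We do not know whether Theorem~\ref{thm:reduction} holds for all valued structures with an oligomorphic automorphism group. The Helly property and the lifting theorem hold in that generality, so it would suffice to find a replacement for Proposition~\ref{prop:local}. It would also be interesting to know whether the Turing reduction in Theorem~\ref{thm:equivalence} can be replaced by a many-one reduction.

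\end{document}
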